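\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\E}{\mathbb E}
\newcommand{\G}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\m}{\mathbf m}
\newcommand{\ii}{\mathrm i}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\numberwithin{equation}{section}
\begin{document}
\title{One-Parameter Scaling for Linear Statistics of Eigenvalues\\ of Two-Dimensional Band Random Matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove the one-parameter scaling hypothesis, to all orders in the inverse conductance, for two-dimensional Gaussian block band matrices whose size is any sufficiently large power of the bandwidth. In the real symmetric case the beta function starts with the weak localization term $-1/\pi$.
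\end{abstract}

\section{Introduction}

This paper shows that one number, the dimensionless conductance, determines the joint cumulants of linear eigenvalue statistics of a two-dimensional band random matrix to all orders. It also shows that this number changes with the size of the matrix according to a universal law.

We begin with the model. A \emph{profile} is a finitely supported probability distribution $S$ on $\mathbb Z^2$ which is invariant under the symmetries of the square and is positive at the origin and its nearest neighbors. Its Fourier transform satisfies $\hat S(p)=1-\varsigma|p|^2+O(|p|^4)$ with $\varsigma>0$. Let $\Lambda=(\mathbb Z/L\mathbb Z)^2$ and $S_{xy}=S(x-y)$. Each site of $\Lambda$ carries $n$ indices, and $[i]$ denotes the site of the index $i$. Let $H$ be the centered Gaussian real symmetric ($\beta=1$) or complex Hermitian ($\beta=2$) matrix of order $nL^2$ with
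\begin{equation}\label{cov}
\E H_{ij}H_{i'j'}=n^{-1}S_{[i][j]}\,(\delta_{ij'}\delta_{ji'}+\chi\,\delta_{ii'}\delta_{jj'}),\qquad \chi:=2/\beta-1.
\end{equation}
This is Wegner's orbital model \cite{W}. It is a band matrix of width $\asymp\sqrt n$ on a torus of side $\sqrt n\,L$. As $n\to\infty$, its eigenvalues $\lambda_j$ follow the semicircle law on $[-2,2]$. For $|E|<2$ and $\eta>0$, consider the linear statistic
\begin{equation}
\mathcal N[\varphi]=\sum_j\varphi\big((\lambda_j-E)/\eta\big).
\end{equation}

For one-dimensional band matrices and $\eta\asymp1$, Li and Soshnikov \cite{LS} proved the Central Limit Theorem when the bandwidth is much larger than the square root of the size. Their result was extended in \cite{JSS}, and in \cite{Sh} to all growing bandwidths. The variance in \cite{LS} differs from the Wigner one because it involves a random walk with steps in the band. For small $\eta$ this walk becomes a diffusion. The resulting Altshuler--Shklovskii formulas \cite{AS} were established by Erd\H os and Knowles \cite{EK} for windows that are not too small in terms of the bandwidth.

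Physics predicts much more. Thouless \cite{T} singled out the number $g$ of levels in a window whose width is the rate of diffusion across the sample. Abrahams, Anderson, Licciardello and Ramakrishnan \cite{AALR} conjectured that $g$ is the only relevant parameter, and that $dg/d\log L$ is a universal function of $g$. For real symmetric models in two dimensions, this function should tend to $-1/\pi$ as $g\to\infty$ \cite{AALR,GLK}. The supporting argument replaces the matrix by a nonlinear sigma model \cite{W,ELK} and appeals to its perturbative renormalizability \cite{BZL}; see \cite{MR} for a rigorous treatment of the latter for the $O(N)$ model. The scope of the hypothesis is discussed in \cite{AKL}.

On the mathematical side, leading-order quantum diffusion is known in dimension one \cite{YY,ER}. In dimension two it is known for polynomial \cite{DYYY} and stretched-exponential \cite{LY} sizes. A renormalized diffusion constant appears in the high-dimensional expansion of \cite{YYY}. A one-parameter family of limit laws in dimension one is constructed in \cite{GR}, and a proof of pure point spectrum for the planar Anderson model is announced in \cite{OAI}. We know of no earlier proof of the two-dimensional scaling law for a random matrix or a random Schr\"odinger operator.

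\section{Statement of Main Results}

Let $G=(H-E-\ii\eta)^{-1}$. For $j\in\mathbb Z^2$, let $e_j$ be multiplication by $\exp(2\pi\ii\,j\cdot x/L)$. A \emph{word} is a random variable
\begin{equation}\label{word}
X=\eta^r\Tr(G_1e_{j_1}G_2e_{j_2}\cdots G_re_{j_r}),\qquad r\ge2,\quad G_i\in\{G,G^*\}.
\end{equation}
If $\varphi$ is a polynomial in $(x\pm\ii)^{-1}$ and $\varphi(x)=O(x^{-2})$, then $\mathcal N[\varphi]$ is a linear combination of words. Such test functions are dense in $C_0(\mathbb R)$. Put
\[
\Pi_0=\eta^2\,\E\Tr GG^*=\E\,\mathcal N\big[(1+x^2)^{-1}\big],\qquad
\Pi_1=\eta^2\,\E\Tr\big(Ge_{(1,0)}G^*e_{(-1,0)}\big).
\]
The ratio $\Pi_1/\Pi_0$ measures how much of the slowest density wave survives for a time of order $1/\eta$. We define the \emph{Thouless energy} $\eta_L$ and the \emph{conductance} $g_L$ by
\begin{equation}\label{thouless}
\Pi_0/\Pi_1=1+\pi^2\quad\text{and}\quad g_L=\Pi_0\qquad\text{at }\eta=\eta_L .
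\end{equation}
We require $\eta_LL^2\in[\omega_0/2,2\omega_0]$, where $\omega_0=2\varsigma\sqrt{4-E^2}$. A solution exists for large $n$ by (\ref{tree}) below, and any solution may be used. The constant $1+\pi^2$ normalizes $g_L$ to units of $e^2/h$.

\begin{thm}\label{thm1}
Fix $\beta$, words $X_1,\dots,X_q$, and an integer $b\ge1$. There are smooth functions $c_l(a)$ of $a>0$, $l\ge q-1$, which depend on nothing else and have the following property. For every $K$ there is $A$ such that, for every profile $S$, every $|E|<2$ and every $A'>A$,
\begin{equation}\label{main}
\kappa(X_1,\dots,X_q)=\sum_{l=q-1}^{K}c_l(a)\,g_L^{1-l}+O(g_L^{-K}),\qquad n^A\le L\le n^{A'},\quad n\to\infty .
\end{equation}
Here $\kappa$ is the joint cumulant, and the words are evaluated on the torus of side $bL$ at $\eta=a\eta_L$. The error is uniform for $a$ in compact sets.
\end{thm}

The case $b=1$ says that two samples with the same conductance have the same statistics to all orders, whatever their sizes, bandwidths, profiles and energies. The second theorem is the scaling law.

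\begin{thm}\label{thm2}
For every integer $b\ge2$ there are numbers $B_l(b)$, depending only on $\beta$, $l$ and $b$, with the following property. For every $K$ there is $A$ such that, for $S,E,A',n,L$ as in Theorem \ref{thm1},
\begin{align}
g_{bL}&=g_L-\frac{\chi}{\pi}\log b+\sum_{l=1}^{K}B_l(b)\,g_L^{-l}+O(g_L^{-K-1}),\label{step}\\
g_L&=n\varsigma(4-E^2)-\frac{\chi}{\pi}\log L+O(1).\label{wl}
\end{align}
For $\beta=1$, there is a single formal series $\mathsf v(g)=-1/\pi+v_1/g+v_2/g^2+\cdots$ such that, for every $b$, the series in (\ref{step}) is the time-$\log b$ map of the equation $dg/d\log L=\mathsf v(g)$.
\end{thm}

\begin{rem}
The expansions are asymptotic and concern the metallic regime $g_L\to\infty$. We do not reach the exponentially large sizes at which $g_L$ should become of order one. We treat only Gaussian entries, and we do not compute the higher coefficients. Some lower bound on $L$ is needed to make the lattice corrections smaller than $g_L^{-K}$.
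\end{rem}

\begin{rem}
We use the characteristic flow, as in \cite{SW,YY}, and Schatten bounds on blocks of the resolvent, as in \cite{LY}. Lemma \ref{soft} plays the role of the sum-zero arguments of \cite{YY}. It shows that the $1/n$ expansion is valid to all orders for polynomially large $L$. We then study the coefficients by means of fermionic replicas \cite{ELK} and Polchinski's flow equation \cite{P}. The required forms of these tools are derived below.
\end{rem}

Section 3 contains the proof of Theorem \ref{thm1}, and Section 4 that of Theorem \ref{thm2}. The Appendix lists standard lattice estimates and proves an a priori bound on the resolvent.

\section{Proof of Theorem \ref{thm1}}

\subsection{Matrix-valued spectral parameters}

We assume that $n\le L\le n^{A'}$ and that $\omega=\eta L^2$ lies in a compact subset of $(0,\infty)$. Define $m$ by $m+m^{-1}=-E-\ii\eta$ and $\im m>0$. Then $|m|^{-2}-1=\eta/\im m$. For $0\le t\le1$ set
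\[
\ell_t=(1-t+L^{-2})^{-1/2},\qquad\text{so that}\qquad |m|^{-2}-t\asymp\ell_t^{-2},\qquad\int_0^1\ell_t^2\,dt\le C\log L .
\]
We write $Y\prec B$ if $\|Y\|_{L^p(\mathbb P)}\le C_{p,\eps}L^\eps B$ for all $p$ and $\eps>0$, uniformly in deterministic parameters such as times, sites and test fields. We call $Y$ \emph{negligible} if $Y\prec L^{-D}$ for every $D$.

Let $\Sigma$ be a diagonal matrix of signs, of arbitrary fixed size, and let $\m=\re m+\ii\Sigma\im m$. A \emph{field} is a map from $\Lambda$ to complex matrices of this size, and $\langle f,h\rangle=\sum_x\tr f_xh_x$. A matrix is \emph{even} if it commutes with $\Sigma$, and \emph{odd} if it anticommutes with $\Sigma$. For a symmetric $\Lambda\times\Lambda$ matrix $V$ and a field $M$, put
\begin{equation}\label{ZM}
Z=-M^{-1}-VM,\qquad \cL w=M^{-1}wM^{-1}-Vw,\qquad W_0=\tfrac12\langle M,VM\rangle-\sum_x\log\det M_x .
\end{equation}
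Thus $\cL$ is the derivative of $M\mapsto Z$. At $M=\m$, it acts as $|m|^{-2}-V$ on odd fields, and as $m^{-2}-V$ or $\bar m^{-2}-V$ on the two blocks of even fields. It will always be invertible, so either $M$ or $Z$ can serve as a coordinate. We write $\partial_x$ for the gradient in $Z_x$, and $\partial_f=\langle f,\partial\rangle$. Differentiation gives $\partial_xW_0=-M_x$.

A \emph{functional} is a germ of an analytic function at $M=\m$, possibly random or vector-valued. We use three terms.
\begin{itemize}
\item It is \emph{invariant} if it is unchanged under $M\mapsto UMU^{-1}$, for constant $U$ near $1$ and for $U=\Sigma$.
\item It is \emph{local at scale $\ell$} if its partial derivatives at $\m$ of each positive order are $\prec$ a power of $L$, and those involving two sites at distance more than $L^\eps\ell$ are negligible for each $\eps>0$.
\item It is \emph{local at $z$} if, in addition, the derivatives involving a site at such a distance from $z$ are negligible.
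\end{itemize}

We parametrize $M$, redundantly, by a pair of fields $\xi=(\phi,\mu)$:
\[
M(\xi)=e^{\phi}(\m+\mu)e^{-\phi}.
\]
Let $F^{(k)}(\xi)$ be the homogeneous Taylor term of degree $k$ of a functional $F$. Let $D_\zeta$ be the derivative in $\xi$ in the direction $\zeta$. With $\square$ running over squares of side $\lceil\ell_t\rceil$, define
\begin{equation}\label{norms}
\|f\|_t=\max_\square\sum_{x\in\square}|f_x|,\qquad |\phi|_t=\|\phi\|_\infty+\|(1-S)\phi\|_t,\qquad |\xi|_t=|\phi|_t+\|\mu\|_t .
\end{equation}
These norms increase with $t$. We write
\begin{itemize}
\item $F\prec_tB$ if $F^{(k)}(\xi)\prec B$ for each $k\ge0$ and all deterministic $\xi$ with $|\xi|_t\le1$;
\item $F=O_t(B)$ if $D_\zeta F\prec_tB$ for all $\zeta$ with $|\zeta|_t\le1$ that are supported in a square of side $\lceil4\ell_t\rceil$.
\end{itemize}
By polarization, such bounds extend to multilinear Taylor coefficients. They are therefore stable under substitution of power series with bounded coefficients and no constant term.

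\begin{lem}\label{coord}
Let $V=tS$. Then $\|Z(\xi)-Z(0)\|_t\prec_t1$. Let $f_1,\dots,f_j$ be fields with $\|f_i\|_t\prec1$ which are negligible at distance $L^\eps\ell_t$ from $z$, for each $\eps>0$. If $F$ is local at scale $\ell_t$ and $F=O_t(B)$, then $\partial_{f_1}\cdots\partial_{f_j}F$ is local at $z$ and is $\prec_tB$. The bound on $(\partial_{f_1}F)^{(k)}$ uses only the Taylor terms of $F$ of degree at most $k+1$.
\end{lem}

\begin{proof}
Let $\Gamma(\phi)_x=\sum_yS_{xy}|\phi_y-\phi_x|^2$, with the Hilbert--Schmidt norm. We have
\[
\Gamma(\phi)=2\re\tr\big(\phi^*(1-S)\phi\big)-(1-S)|\phi|^2 .
\]
Summing this against a smooth bump of width $\ell_t$ gives
\begin{equation}\label{cacc}
\|\Gamma(\phi)\|_t\le C|\phi|_t^2 .
\end{equation}
The Leibniz rule now yields $|\phi\phi'|_t\le C|\phi|_t|\phi'|_t$. Also $|\mu|_t\le C\|\mu\|_t$. The function $q(M)=M^{-1}+|m|^{-2}(M-2\re m)$ vanishes at $\m$, and
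\begin{equation}\label{Zxi}
Z(\xi)=-2|m|^{-2}\re m+(|m|^{-2}-V)M(\xi)-e^\phi q(\m+\mu)e^{-\phi}.
\end{equation}
This proves the first claim.

We have $DZ(0)\xi=\cL([\phi,\m]+\mu)$. Solve $DZ(0)\xi=f$ with $\phi$ odd and $\mu$ even. This defines a right inverse $\mathcal J$. By Appendix A, $|\mathcal Jf|_t\le C\log L\,\|f\|_t$, and the kernel of $\mathcal J$ is negligible beyond $L^\eps\ell_t$. Then $\partial_fF=D_{\zeta(\xi)}F(\xi)$, where
\[
\zeta(\xi)=\mathcal J\sum_{i\ge0}\big[(DZ(0)-DZ(\xi))\mathcal J\big]^if .
\]
Each Taylor term of $\zeta(\xi)$ has norm $\prec1$ and is negligible far from $z$. A smooth partition of unity splits it into $O(L^{2\eps})$ directions admissible in the definition of $O_t$. Locality follows from $\partial_fF=\langle\cL^{-1}f,\nabla_MF\rangle$, since each Taylor term of $\cL^{-1}$ is a finite product of $\cL(\m)^{-1}$ and multiplication operators. Iteration gives the result for every $j$.
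\end{proof}

\subsection{Invariant local functionals}

Summing over a square of side $\ell_t$ could cost a factor $\ell_t^2$. The next lemma shows that invariance reduces the cost to the square of the functional's own scale.

\begin{lem}\label{soft}
Let $s\le t$ and $k\ge1$. For $z\in\Lambda$, let $\psi_z$ be invariant and local at $z$ at scale $\ell_s$. Suppose that $\psi_z^{(j)}(\xi)\prec B$ for $1\le j\le k$ and $|\xi|_s\le1$, where $B\ge L^{-C}$. Then, for $|\xi|_t\le1$ and every square $\square$ of side $\lceil\ell_t\rceil$,
\[
\sum_{z\in\square}|\psi_z^{(k)}(\xi)|\prec B\ell_s^2 .
\]
In particular, $\psi_z\prec_sB$ implies $\sum_z\psi_z=O_t(B\ell_s^2)$.
\end{lem}

\begin{proof}
Put $r=L^\eps\ell_s$. If $r>L/10$, the claim is trivial up to a factor $L^{C\eps}$. Otherwise let $d_z$ be the sum of $|\mu|+|(1-S)\phi|+\Gamma(\phi)$ over the square of radius $3r$ centered at $z$. By (\ref{cacc}),
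\begin{equation}\label{dz}
d_z\le CL^{2\eps},\qquad\sum_{z\in\square}d_z\le CL^{4\eps}\ell_s^2 .
\end{equation}
Let $\vartheta$ be a smooth cutoff which equals $1$ within distance $r$ of $z$ and vanishes beyond $2r$. Set $\tilde\phi=\vartheta(\phi-\phi_z)$ and $\tilde\mu=\vartheta\mu$. We have $\sum|(1-S)\vartheta|+\sum\Gamma(\vartheta)\le C$. Hence (\ref{osc}), the Leibniz rule and the Cauchy--Schwarz inequality give
\[
|\tilde\phi|_s\le L^{C\eps}\sqrt{d_z},\qquad\|\tilde\mu\|_s\le d_z .
\]

We need the coefficient of $\lambda^k$ in $\psi_z(\lambda\xi)$. By locality, we may replace $\xi$ by $(\phi_z+\tilde\phi,\tilde\mu)$ with a negligible error. By invariance, we may then replace $\lambda(\phi_z+\tilde\phi)$ by
\[
\phi'=\log\big(e^{-\lambda\phi_z}e^{\lambda(\phi_z+\tilde\phi)}\big).
\]
Every monomial in $\phi'$ contains $\tilde\phi$. So each $\lambda$-coefficient of $\phi'$ has $|\cdot|_s$ norm at most $L^{C\eps}\sqrt{d_z}$.

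The term of $\psi_z$ that is linear in $\phi'$ vanishes. Indeed, $[\phi',\m]$ is odd, and $\psi_z$ is invariant under $\Sigma$. Every other term contains $\tilde\mu$ or two factors from $\phi'$. Therefore $\psi_z^{(k)}(\xi)\prec L^{C\eps}Bd_z$ up to a negligible error, and (\ref{dz}) gives the first claim.

For the second claim, polarize and observe that only $O(L^{2\eps})$ squares contribute to $D_\zeta\sum_z\psi_z$.
\end{proof}

\subsection{The local law}

Let $H_t$ be the matrix Brownian motion with $H_0=0$ and $H_1\overset{d}{=}H$. Take $V=tS$ in (\ref{ZM}), and define
\[
\G=(H_t\otimes1-Z)^{-1},\qquad\Psi_t(M)=\log\det(H_t\otimes1-Z)-nW_0 .
\]
We write $\G_{ij}$ for the small matrix entries of $\G$, and $\G_{xy}$ for its blocks indexed by sites. At $M=\m$, the matrix $\G$ is a direct sum of copies of $G_t=(H_t+m^{-1}+tm)^{-1}$ and $G_t^*$. Note that $G_1=G$. Put
\[
u_x=\frac1n\sum_{[i]=x}\G_{ii}-M_x,\qquad\mathcal T_{xy}B=\frac1n\sum_{[i]=x,\,[j]=y}\G_{ij}B\G_{ji}.
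\]
Then
\begin{equation}\label{uT}
u=-n^{-1}\partial\Psi,\qquad\mathcal T-\cL^{-1}=\partial u=-n^{-1}\partial^2\Psi .
\end{equation}
At fixed $M$ we have $\Psi_0=0$ and $\dot Z=-SM$. It\^o's formula gives
\begin{equation}\label{ito}
d\Psi=dN-\frac12\sum_z\big(n\tr u_z(Su)_z+\chi\,\mathsf c_z\big)dt,
\end{equation}
where
\[
dN=\sum_{i,j}\tr\G_{ji}\,dH_{ij},\qquad\mathsf c_z=\frac1n\sum_{[i]=z}\sum_jS_{z[j]}\tr(\G_{ij}^2).
\]

\begin{prop}\label{local}
For all $0\le s\le t\le1$, the functional $\Psi_s$ is invariant, is local at scale $\ell_s$, and satisfies $\Psi_s=O_t(1)$. Moreover, $u_x\prec_t1/n$ at time $t$.
\end{prop}

\begin{proof}
Invariance is clear. Let $\tau\le1$ be the largest time up to which the following bounds hold at $M=\m$, with $\Sigma=\mathrm{diag}(1,-1)$, for all $x$ and $y$:
\begin{equation}\label{stop}
|u_x|\le n^{-1/2},\qquad|\partial_yu_x|\le n^{-1/2},\qquad\sum_y|\partial_yu_x|\le n^{-1/2}\ell_t^2 .
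\end{equation}
The same bounds then hold, up to constants, for every $\Sigma$. Until the last step, quantities at time $t$ are multiplied by $1_{\{t\le\tau\}}$. Appendix B proves the following a priori bound.

\begin{lem}\label{apriori}
On $\{t\le\tau\}$, the blocks of $G_t$ satisfy $\|(G_t)_{xy}\|\prec1$. They are negligible for $|x-y|\ge L^\eps\ell_t$.
\end{lem}

Expand $\G$ in powers of $Z(\xi)-Z(0)$. By Lemma \ref{apriori}, each site sum can be restricted to a ball of radius $CL^\eps\ell_t$. Lemma \ref{coord} then shows that $\|\G_{xy}\|\prec_t1$ and that $\G_{xy}$ is local at $x$. Since $\nabla_M\Psi=-n\cL u$, the functional $\Psi$ is local.

Let $\alpha_k$ be the largest $\alpha\in[0,1]$ such that $u^{(k)}_x(\xi)\prec n^{-\alpha}$ for all $t$, $x$ and $|\xi|_t\le1$. By (\ref{stop}) and locality, $\alpha_0,\alpha_1\ge1/2$. Set $\rho_k=\min_{i+j\le k+1}(\alpha_i+\alpha_j)$.

We apply Lemma \ref{soft} at time $s$, in degrees at most $k+1$, to three invariant families:
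\begin{itemize}
\item to $\tr u_z(Su)_z$, with $B=n^{-\rho_k}$;
\item to $\mathsf c_z$, with $B=1$;
\item to $\psi_z=\big((S_{zy}/n)^{1/2}\tr\G_{ij}\big)_{y,\,[i]=z,\,[j]=y}$, in the Euclidean norm, with $B=1$.
\end{itemize}
The quadratic variation of $(D_\zeta N)^{(k)}$ grows at rate at most $2\sum_z|(D_\zeta\psi_z)^{(k)}|^2\prec\ell_s^2$. We integrate (\ref{ito}) and use the Burkholder--Davis--Gundy inequality. For $s\le t$ and $\xi,\zeta$ as in the definition of $O_t$, this gives
\begin{equation}\label{master}
(D_\zeta\Psi_s)^{(j)}(\xi)\prec1+n^{1-\rho_k},\qquad j\le k .
\end{equation}
By (\ref{uT}) and Lemma \ref{coord}, it follows that $\alpha_k\ge\min(1,\rho_k)$.

If $k\ge2$ and $i+j\le k+1$, then $\min(i,j)<k$. Induction therefore gives $\alpha_k\ge1/2$ for all $k$. Hence $\rho_k\ge1$ and $\alpha_k=1$. Now (\ref{master}) says that $\Psi_s=O_t(1)$.

Consequently $u_x\prec1/n$ and $\partial_yu_x\prec1/n$. By locality, $\sum_y|\partial_yu_x|\prec\ell_t^2/n$. These bounds improve (\ref{stop}) by a power of $n$. The quantities in (\ref{stop}) are Lipschitz in $(t,H_t)$ with constant $L^C$. A union bound over a time grid of mesh $L^{-C'}$, with $C'$ large, shows that $\mathbb P(\tau<1)$ is negligible. Since $\|G_t\|\le CL^2$ always, the indicators can be removed.
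\end{proof}

\subsection{Expansion to all orders}

Words are derivatives of $\log\det$. Given (\ref{word}), reserve $r$ indices of $\Sigma$ whose signs match $G_1,\dots,G_r$. Add to $Z$ the source
\begin{equation}\label{source}
\eta\sum_{i=1}^r\epsilon_i\,e_{j_i}E_{i,i+1},
\end{equation}
where $E_{i,i+1}$ are matrix units and the indices are cyclic. This multiplies the determinant by $\det(1-\epsilon_1\cdots\epsilon_r\eta^rG_1e_{j_1}\cdots G_re_{j_r})$. So $X=-\partial_{\epsilon_1}\cdots\partial_{\epsilon_r}\log\det$ at $\epsilon=0$. Each summand of (\ref{source}) is admissible in Lemma \ref{coord} at $t=1$.

\begin{prop}\label{expansion}
For all words and every $K$,
\[
\kappa(X_1,\dots,X_q)-\sum_{l\le K}n^{1-l}\kappa_l\prec n^{-K}.
\]
Here $\kappa_l$ is independent of $n$. It is the value at $t=1$ of an analytic function on $[0,1]$. The Taylor series of this function at $0$ is the coefficient of $n^{1-l}$ in the Wick expansion of the same cumulant, with $G_t$ in place of $G$.
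\end{prop}

\begin{proof}
Consider the family $F_t(M_1,\dots,M_q)=\E\prod_i\Psi_t(M_i)$, for all $q\ge0$ and all sizes of the fields. We have
\[
\frac{d[N(M),N(M')]}{dt}=\frac1n\sum_{i,j}S_{[i][j]}\tr\G_{ij}(M)\big(\tr\G_{ji}(M')+\chi\tr\G_{ij}(M')\big).
\]
For $\beta=1$, also $\G_{ij}(M)^T=\G_{ji}(M^T)$ and $M(\phi,\mu)^T=M(-\phi^T,\mu^T)$. Hence the part of this bracket with $[i]=z$, and likewise $\mathsf c_z$, is a linear combination of entries of $S_{zy}\mathcal T_{zy}$. These entries are evaluated at $M\oplus M'$, $M\oplus M'^T$ or $M\oplus M^T$. Substituting (\ref{uT}) in It\^o's formula, we obtain a closed linear system
\begin{equation}\label{hier}
\dot F=(\mathcal A_0+n^{-1}\mathcal A_1)F .
\end{equation}
The operators do not depend on $n$. The operator $\mathcal A_0$ collects the terms with $\cL^{-1}$. Its $q$-th component involves only components of lower index. The operator $\mathcal A_1$ collects the terms with $\partial^2\Psi$ and $(\partial\Psi)^2$. Both preserve invariance and locality in each variable separately.

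Say that a family with these two properties has \emph{size $B$} if its $q=0$ component is $\prec B$ and, for each $q\ge1$, all Taylor terms of
\[
D_{\zeta_1}\cdots D_{\zeta_q}F_s(\xi_1,\dots,\xi_q)
\]
are $\prec B$. Here $\xi_i,\zeta_i$ are as in the definition of $O_{t_i}$, with arbitrary $t_i\ge s$. By Proposition \ref{local} and H\"older's inequality, the true family has size $1$.

The maps $F\mapsto\int_0^s\mathcal A_jF$ preserve size. To see this, take one term of $\mathcal A_jF$. It acts on one variable, or on two, and is a sum over $z$. Choose a variable $M_i$ on which it acts, and take the prescribed derivatives in all other variables. By Lemma \ref{coord}, the summand at time $s'$ is then a functional of $M_i$ which is invariant, local at $z$, and $\prec_{s'}B$. By Lemma \ref{soft}, the sum is $O_{t_i}(B\ell_{s'}^2)$. Integration over $s'$ costs only a logarithm.

The system (\ref{hier}) has a unique formal solution $\sum_ln^{-l}F_l$ with the given initial data. It is found by recursion in $l$ and $q$, and each $F_l$ is analytic in $t\in[0,1]$. The remainders $R_K=F-\sum_{l<K}n^{-l}F_l$ vanish at $t=0$ for $K\ge1$, and satisfy
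\[
\dot R_K=\mathcal A_0R_K+n^{-1}\mathcal A_1R_{K-1}.
\]
Induction on $K$ and $q$ shows that $R_K$ has size $n^{-K}$.

Differentiating in the sources (\ref{source}) gives the expansion of the moments of the derivatives of $\Psi_1$, and hence of their cumulants. The deterministic term $nW_0$ affects only the mean. Finally, the Wick expansion solves (\ref{hier}) as a formal series in $t$. Uniqueness identifies its coefficients with those of the $F_l$.
\end{proof}

\subsection{A heat equation for the coefficients}

From now on the argument is deterministic. We specify a space $\mathfrak p$ of matrices and a group $\mathbb G$.
\begin{itemize}
\item For $\beta=2$, $\mathfrak p$ consists of all matrices, and $\mathbb G$ is the general linear group.
\item For $\beta=1$, replace $\Sigma$ by $\Sigma\oplus\Sigma$. Put $B^\dagger=JB^TJ^{-1}$ with $J=\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$. Then $\mathfrak p=\{B:B=B^\dagger\}$ and $\mathbb G=\{U:U^\dagger U=1\}$. A source $Z$ of the original size is embedded as $Z\oplus Z^T$.
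\end{itemize}
The fields $Z,M,\mu$ now take values in $\mathfrak p$, and $\phi$ takes values in the Lie algebra of $\mathbb G$. Invariance refers to $\mathbb G$. With $\{A\},\{A'\}$ dual bases of $\mathfrak p$ for the trace form, set
\[
\partial_f\cdot\partial_h=\sum_A\partial_{fA}\partial_{hA'}\quad(f,h\text{ scalar}),\qquad
\Delta_V=\sum_{x,y}V_{xy}\,\partial_x\cdot\partial_y,\qquad\hbar=\frac2{\beta n}.
\]

Let $H$ have the covariance (\ref{cov}) with $V$ in place of $S$. Put $P=\det(H\otimes1-Z)^{\beta/2}$, which is a Pfaffian when $\beta=1$. Under a variation $\dot V$ at fixed $Z$,
\begin{equation}\label{heat}
(\E P)^{\textstyle\cdot}=-\tfrac\hbar2\Delta_{\dot V}\E P .
\end{equation}
Indeed, both sides are equal to
\[
\frac\beta{4n}\,\E\Big\{P\sum_{i,j}\dot V_{[i][j]}\big(\tr\G_{ij}\tr\G_{ji}-\tr\G_{ii}\G_{jj}-\chi\tr\G_{ij}^2\big)\Big\}.
\]
For the left side this is Gaussian integration by parts. For the right side, use $\sum_AABA'=\tr B$ when $\beta=2$. When $\beta=1$, use $\sum_AABA'=\frac12(\tr B-B^\dagger)$ and $\G_{ji}^\dagger=\G_{ij}$.

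It follows that, as a formal series in $V$,
\[
W:=\hbar\log\E P=\hbar\log\Big(e^{-\hbar\Delta_V/2}\exp\big(\hbar^{-1}\textstyle\sum_x\log\det(-Z_x)\big)\Big)=\sum_{l\ge0}\hbar^lW_l .
\]
By Wick's formula, $W_l$ is the sum of the connected diagrams with $l$ loops, whose lines are $-V$ and whose vertices are derivatives of $\log\det$. Summing the tree subdiagrams moves the vertices from $Z$ to $Z+VM=-M^{-1}$. Summing the two-valent vertices replaces each line by
\begin{equation}\label{line}
-V(1-\mathcal MV)^{-1},\qquad\mathcal Mw=MwM .
\end{equation}
Thus $W_0$ is given by (\ref{ZM}), and $W_1=-\frac12\log\det(1-\mathcal MV)$ on $\mathfrak p$-valued fields. For $l\ge2$, $W_l$ is a finite sum of diagrams, rational in $(V,M)$.

These formulas define $W_l$ whenever $\cL$ is invertible, even if $V$ has negative entries. Equation (\ref{heat}) persists by rational continuation. Along a path $V_t$, at fixed $M$, it reads
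\begin{equation}\label{polch}
\dot W_l=-\frac12\sum_{\substack{i+j=l\\ i,j\ge1}}\langle\partial W_i,\dot V\partial W_j\rangle-\frac12\Delta_{\dot V}W_{l-1},\qquad l\ge1 .
\end{equation}

Let $\Sigma$, before doubling, have $\nu$ signs of each kind. Place the sources of $X_1,\dots,X_q$ on disjoint sets of indices. Let $\kappa_l(\nu)$ be the coefficient of $n^{1-l}$ in $(-1)^q\hbar^{-1}W$, differentiated once in every $\epsilon_i$ at $\epsilon=0$, with $V=S$.

\begin{lem}\label{replica}
For large $\nu$, $\kappa_l(\nu)$ agrees with a polynomial in $\nu$ of degree at most $l+1$. Its value at $\nu=0$ is $\kappa_l$, and $\kappa_l=0$ for $l<q-1$.
\end{lem}

\begin{proof}
Take $V=tS$, and expand formally in $t$. The derivative in question is
\[
\sum_{j\ge0}\frac{\nu^j}{j!}\,\kappa(X_1,\dots,X_q,\underbrace{Y,\dots,Y}_{j}),\qquad Y=\log|\det G_t^{-1}|^2 .
\]
By Euler's formula for connected ribbon graphs, a cumulant of $q+j$ traces contains $n^{1-l}$ only if $l\ge q+j-1$. This proves the lemma for each Taylor coefficient in $t$. All the functions involved are analytic on $[0,1]$, so the lemma holds at $t=1$.
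\end{proof}

We now enlarge the class of profiles. Call $\hat S$ \emph{admissible} if it is smooth and square-symmetric, $\hat S(0)=1$, and $-1<\hat S(p)\le1-c|p|^2$ on $[-\pi,\pi]^2$ for some $c>0$. This class is convex and contains all profiles. We define $\kappa_l$ on it by Lemma \ref{replica}, whose polynomial identity does not use positivity.

\subsection{Only three directions matter}

Let $\alpha$ parametrize a line segment of admissible pairs $(\hat S,E)$. We will show that a change of $\alpha$ can be compensated by changes of $n$ and $\eta$.

Linearizing (\ref{polch}) gives the following equation, at fixed $M$, for a series $I=\sum_l\hbar^lI_l$:
\begin{equation}\label{lin}
\dot I=-\langle\partial(W-W_0),\dot V\partial I\rangle-\tfrac\hbar2\Delta_{\dot V}I .
\end{equation}
Write $W'[V_1]$ for the derivative of $W$ in $V$ in the direction $V_1$, at fixed $Z$. The following series solve (\ref{lin}):
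\begin{align*}
I^\alpha&=W'[\partial_\alpha S]+(\partial_\alpha E)\langle1,\partial W\rangle,&
I^1&=W-\hbar\partial_\hbar W+W'[V-S],\\
I^2&=\langle Z-E,\partial W\rangle+2W'[V-S],&
I^3&=\langle1,Z\rangle+\langle1,(S-V)\partial W\rangle .
\end{align*}
The first three generate symmetries of (\ref{heat}). These are the translations of $V$ and $Z$, and the scalings $\lambda W(\lambda V,Z;\hbar/\lambda)$ and $W(\lambda^2V,\lambda Z;\hbar)$. The last series is checked by substitution.

At $V=S$, the derivatives of $\hbar^{-1}I^\alpha$, $\hbar^{-1}I^1$ and $\hbar^{-1}I^2$ in the sources (\ref{source}) are obtained by applying $\partial_\alpha$, $n\partial_n$ and $\eta\partial_\eta$ to the corresponding derivatives of $\hbar^{-1}W$. The derivatives of $I^3$ vanish, because $r\ge2$.

At $V=0$, each coefficient of these four series is a sum of translates of an invariant functional that is local at scale $1$. The leading coefficients $Q_i=I^i_0$ are
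\begin{equation}\label{Q}
\begin{gathered}
Q_1=\tfrac12\langle M,SM\rangle-\sum_x\log\det M_x,\qquad Q_2=\langle M,SM\rangle+\sum_x\tr(1+EM_x),\\
Q_3=-\sum_x\tr(M_x+M_x^{-1}).
\end{gathered}
\end{equation}

We join $V=0$ to $V=S$ by a path which adds the large momenta first. Let $\vartheta:[0,\infty)\to[0,1]$ be smooth, equal to $1$ on $[0,2]$ and to $0$ on $[3,\infty)$. Set
\[
\hat V_t=\hat S\,\big[1-(1-t)\vartheta\big(\ell_t^2(1-\hat S)\big)\big].
\]
Then $V_0=0$, $V_1=S$, and $|m|^{-2}-\hat V_t\asymp\ell_t^{-2}+|p|^2$.

For the rest of this section, replace the norms (\ref{norms}) by
\[
[f]_{j,t}=\max_{i\le j}\ell_t^i\|\nabla^if\|_\infty,\qquad\|f\|_t=\ell_t^2[f]_{1,t},\qquad|\xi|_t=[\phi]_{3,t}+\|\mu\|_t ,
\]
where $\nabla$ is the lattice gradient. The symbols $\prec_t$ and $O_t$ now refer to these norms.

Lemma \ref{coord} remains true with $V=V_t$. Indeed, $[\cdot]_{3,t}$ is submultiplicative up to a constant, $[\mu]_{3,t}\le C\|\mu\|_t$, and $\|(|m|^{-2}-V_t)f\|_t\le C[f]_{3,t}$. So (\ref{Zxi}) applies as before. The bound on $\mathcal J$ is in Appendix A.

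The symbol of $\dot V_t$ is bounded, is smooth on the scale $1/\ell_t$, and is supported in $|p|\le C/\ell_t$. Let $f_z$ be the kernel of $\dot V_t$, and $h_z$ the kernel with symbol $\vartheta(\ell_t^2(1-\hat S)/2)$, both centered at $z$. Then
\begin{equation}\label{split}
\dot V_t=\sum_zf_z\otimes h_z,\qquad\|f_z\|_t+\|h_z\|_t\le C,
\end{equation}
and both kernels are admissible in Lemma \ref{coord}.

\begin{lem}\label{marginal}
We have $Q_i=O_t(1)$. Let $\psi_z$ be the translates of a square-symmetric invariant functional which is local at $0$ at scale $\ell_s$. Suppose that $\psi_z\prec_sB$, with $B\ge L^{-C}$. Then there is a vector $\mathbf b\in\mathbb C^3$, linear in $\psi$, such that $|\mathbf b|\prec B\ell_s^2$ and
\[
\sum_z\psi_z-\mathbf b\cdot Q=O_t(B\ell_s^3/\ell_t)\qquad\text{for all }t\ge s .
\]
\end{lem}

\begin{proof}
Let $|\xi|_t\le1$, fix $z$, and put $\theta=\ell_s/\ell_t$. By invariance we may replace $\phi$ by $\phi'=\log(e^{-\phi_z}e^\phi)$, which vanishes at $z$. All estimates below are understood for each Taylor term in $\xi$. Put
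\[
J_i=\nabla_i\phi'(z),\qquad v_i(x)=\frac L{2\pi}\sin\frac{2\pi(x-z)_i}L .
\]
Cut the fields off smoothly at distance $L^\eps\ell_s$ from $z$; no cutoff is needed if this exceeds $L/10$. By Taylor's formula, the four fields
\[
v\cdot J,\qquad\phi'-v\cdot J,\qquad\mu_z,\qquad\mu-\mu_z
\]
then contribute at most $\theta,\theta^2,\theta^2,\theta^3$ to $|\cdot|_s$, up to factors $L^{C\eps}$. As before, $\psi_z$ has no term linear in $\phi'$. Thus
\[
\psi_z(\xi)-\psi_z(0)=\psi_z^{(1)}(0,\mu_z)+\psi_z^{(2)}(v\cdot J,0)+\text{terms}\prec B\theta^3 .
\]

Both displayed forms are invariant under the centralizer of $\Sigma$ in $\mathbb G$. This is a product of two general linear groups or of two symplectic groups. Its invariant linear forms on $\mathfrak p$ are spanned by the traces $\tr_\pm$ of the two diagonal blocks. The quadratic form depends only on the odd parts of $J_1,J_2$, because the first derivative of $\psi_z$ at $\m$ vanishes on odd fields. On odd matrices there is only one invariant quadratic form, up to a scalar. Square symmetry removes the mixed term in $J_1,J_2$ and makes the two pure terms equal. Therefore
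\begin{equation}\label{jet}
\psi_z(\xi)-\psi_z(0)=a_+\tr_+\mu_z+a_-\tr_-\mu_z+a_0\sum_i\tr[J_i,\m]^2+\text{terms}\prec B\theta^3 ,
\end{equation}
where $a_\pm,a_0\prec B\ell_s^2$.

The same formula holds for the densities of (\ref{Q}), with error $\prec\ell_t^{-3}$. Put $\varrho=m-\bar m$. Up to $O(L^{-2})$, their vectors $(a_+,a_-,a_0)$ are
\[
(\varrho,-\varrho,-\varsigma/2),\qquad(\varrho,-\varrho,-\varsigma),\qquad(-\varrho\bar m,\varrho m,0).
\]
These vectors are linearly independent. Choose $\mathbf b$ to match the three coefficients in (\ref{jet}). Only $O(L^{2\eps}\ell_t^2)$ sites contribute to $D_\zeta$. Summing the remainders over them proves the bound on $\sum_z\psi_z-\mathbf b\cdot Q$. The densities of $Q_i$ have Taylor terms of positive degree $\prec\ell_t^{-2}$, so $Q_i=O_t(1)$.
\end{proof}

\begin{prop}\label{CS}
For $l\ge1$ we have $W_l=O_1(1)$ at $V=S$. For every $K$ there are $\delta>0$ and polynomials $\gamma_i=\sum_{l\le K}\gamma_{i,l}\hbar^l$, with $\gamma_{i,l}\prec1$, such that at $V=S$
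\[
\Big(I^\alpha-\sum_{i=1}^3\gamma_iI^i\Big)_l=O_1(L^{-\delta}),\qquad l\le K .
\]
The same $\gamma_i$ can be used for the parameters $(L,\eta)$ and $(bL,a\eta)$.
\end{prop}

\begin{proof}
Insert (\ref{split}) in (\ref{polch}). By induction on $l$ and Lemma \ref{coord}, $\dot W_l$ at time $s$ is a sum $\sum_z\psi_z$ as in Lemma \ref{marginal}, with $B=1$. For $l=1$ we use $\partial W_0=-M$. Hence $\dot W_l=O_t(\ell_s^2)$. Integration shows that $W_l(V_t)$ is local at scale $\ell_t$ and is $O_t(1)$. The same argument applies to all coefficients of $I^\alpha$ and $I^i$.

Put $\tilde I=I^\alpha-\sum_i\gamma_iI^i$ and $\bar\ell_t=\min(\ell_t,L^\delta)$. We choose the $\gamma_{i,l}$ inductively so that
\begin{equation}\label{decay}
\tilde I_l(V_t)=O_t(1/\bar\ell_t)\qquad\text{for all }t .
\end{equation}
The right side of (\ref{lin}) at order $l$ involves only $\tilde I_j$ with $j<l$. By the induction hypothesis, Lemma \ref{marginal} applies to it at time $s$ with $B=1/\bar\ell_s$. Call the resulting vector $\mathbf b(s)$, so that $|\mathbf b(s)|\prec\ell_s^2/\bar\ell_s$. The lemma also applies to the initial value $\tilde I_l(V_0)$. It gives a vector $\mathbf b^0-\gamma_{\cdot,l}$, where $\mathbf b^0$ is already determined. Therefore
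\[
\tilde I_l(V_t)=\Big(\mathbf b^0-\gamma_{\cdot,l}+\int_0^t\mathbf b(s)\,ds\Big)\cdot Q+O_t\Big(\frac1{\ell_t}+\int_0^t\frac{\ell_s^3\,ds}{\bar\ell_s\ell_t}\Big).
\]
The last term is $O_t(1/\bar\ell_t)$, because $\ell_s/\bar\ell_s$ increases with $s$. Choose $\gamma_{\cdot,l}$ so that the coefficient of $Q$ vanishes at the time when $\ell_t=L^\delta$. This coefficient is then $\prec1/\bar\ell_t$ both before and after that time. This proves (\ref{decay}).

It remains to compare the two sets of parameters. We use the same function $\ell_t$ for both. The constants $\gamma_{i,l}$ involve only times with $\ell_t\le L^\delta$. They are built from moments of derivatives of finitely many diagrams. At these times, the convolution kernels in the diagrams are negligible beyond distance $L^{2\delta}$ and have size at most $L^{C\delta}$. Changing the torus changes their periodizations negligibly. The values of $m$ differ by $O(L^{-2})$, and the functions $v_i$ differ by $O(L^{-2+6\delta})$ in the relevant range. So the two sets of constants differ by $O(L^{-2+C_K\delta})$. For small $\delta$ this is $O(L^{-1})$, and the difference can be absorbed in the error.
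\end{proof}

\subsection{Completion of the proof}

Let $\mathcal O$ be the series $\sum_ln^{1-l}\kappa_l$ for the cumulant in Theorem \ref{thm1}, with parameters $(bL,a\eta)$. Regard $\Pi_0$ and $\Pi_1$, with parameters $(L,\eta)$, as series of the same kind. All series are truncated at a fixed large order. By Proposition \ref{CS} and Lemma \ref{coord}, their coefficients are $\prec1$, together with all derivatives in $\omega$ and $a$.

For each large $\nu$, Proposition \ref{CS} says that $\partial_\alpha$ acts on all three series as $\gamma_1n\partial_n+\gamma_2\eta\partial_\eta$, up to coefficients $\prec L^{-\delta}$. Hence every coefficient of the Jacobian
\begin{equation}\label{jac}
\det\frac{\partial(\mathcal O,\Pi_0,\Pi_1)}{\partial(\alpha,\log n,\log\eta)}
\end{equation}
is $\prec L^{-\delta}$. By Lemma \ref{replica}, each coefficient is a polynomial in $\nu$ of bounded degree. Lagrange interpolation gives the same bound at $\nu=0$, which is the case we need.

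The leading terms come from $W_0$. With $p_0=0$ and $p_1=(2\pi/L,0)$, the leading term of $\Pi_j$ is $n\eta^2L^2/(|m|^{-2}-\hat S(p_j))$. Thus, up to a relative error $o(1)$,
\begin{equation}\label{tree}
\Pi_0=n\omega\im m,\qquad\Pi_0/\Pi_1=1+\pi^2\omega_0/\omega .
\end{equation}
The leading Jacobian of $(\Pi_0,\Pi_1)$ in $(\log n,\log\eta)$ is therefore nondegenerate. We can solve the equations $\Pi_0=g$ and $\Pi_0/\Pi_1=1+\pi^2$ for $n$ and $\omega$ as formal series in $1/g$. Substitution gives
\[
\mathcal O=\sum_{l\ge q-1}c_l(a;S,E,L)\,g^{1-l}.
\]
The coefficients and their derivatives in $a$ are $\prec1$. By (\ref{jac}) and the chain rule,
\begin{equation}\label{univ}
\partial_\alpha c_l\prec L^{-\delta}.
\end{equation}

Next we remove the dependence on $L$. Let $\sigma$ be a smooth compactly supported radial function with $\sigma(0)=1$ and $0\le\sigma(p)\le1-c|p|^2$ on its support. For small $\epsilon$, the symbol $\hat S_\epsilon(p)=\sigma(p/\epsilon)$ is admissible.

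For this symbol, every line (\ref{line}) carries a momentum of size $O(\epsilon)$. The diagrams contributing up to a given order have bounded degrees. So, for $\epsilon$ small enough, conservation of momentum modulo $2\pi$ is the same as exact conservation. A diagram with $l$ loops is then $(nL^2)^{1-l}$ times a sum over integer momenta $j$. This sum depends on $L$ only through the values $\sigma(2\pi j/(L\epsilon))$.

Let $L\le L'\le2L$ and $\lambda=L'/L$. It follows that all three series are unchanged under
\[
(n,\eta,\hat S_\epsilon,L)\mapsto(n/\lambda^2,\eta,\hat S_{\epsilon/\lambda},L').
\]
Consequently $c_l(a;S_\epsilon,E,L)=c_l(a;S_{\epsilon/\lambda},E,L')$. Combining this with (\ref{univ}) along line segments, we obtain
\[
c_l(a;S,E,L)-c_l(a;S',E',L')\prec L^{-\delta},\qquad L\le L'\le2L,
\]
for any two admissible pairs. Summation over dyadic scales shows that $c_l(a;S,E,L)$ converges, with error $\prec L^{-\delta}$, to a limit $c_l(a)$ independent of $S$ and $E$. All derivatives in $a$ are $\prec1$, so interpolation shows that the convergence holds in $C^\infty$.

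Finally, apply Proposition \ref{expansion} to the true cumulant and to $\Pi_0,\Pi_1$. By (\ref{tree}) and the implicit function theorem, the true values of $n$ and $\eta_LL^2$ agree with the formal solutions at $g=g_L\asymp n$ to any prescribed order. Expanding through order $K+1$, we get
\[
\kappa(X_1,\dots,X_q)-\sum_{l\le K+1}c_l(a)\,g_L^{1-l}\prec n^{-K-1}+nL^{-\delta}.
\]
Taking $A=(K+2)/\delta$ yields (\ref{main}). \qed

\section{Proof of Theorem \ref{thm2}}

\subsection{The scaling map}

Apply Theorem \ref{thm1} to $\Pi_0$ and $\Pi_1$ on the torus of side $bL$, with $a=\eta_{bL}/\eta_L$. To leading order, $\Pi_0=ab^2g_L$ and $\Pi_0/\Pi_1=1+\pi^2/(ab^2)$. So equation (\ref{thouless}) determines $a$ as a universal asymptotic series $b^{-2}+O(1/g_L)$. Substitution in $\Pi_0$ gives (\ref{step}), with some universal constant $B_0(b)$ in place of $-\chi\pi^{-1}\log b$.

Suppose that (\ref{wl}) holds. Apply the expansion just obtained $j=\lfloor\log n\rfloor$ times in succession. Comparison with (\ref{wl}) gives
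\[
jB_0(b)=-\chi\pi^{-1}j\log b+O(1).
\]
Letting $n\to\infty$ identifies $B_0(b)$.

By uniqueness of asymptotic expansions, the formal maps $g_L\mapsto g_{bL}$ commute for different $b$. Each is tangent to the identity in the variable $1/g$. It is therefore the time-one map of a unique formal vector field $\mathsf v_b(g)\partial_g$, with $\mathsf v_b=B_0(b)+O(1/g)$. These fields commute, which means that $\mathsf v_b\mathsf v_2'=\mathsf v_2\mathsf v_b'$. For $\beta=1$ we have $B_0(2)\ne0$, so $\mathsf v_b/\mathsf v_2$ is the constant $\log b/\log2$. Thus we may take $\mathsf v=\mathsf v_2/\log2$.

\subsection{The logarithmic correction}

It remains to prove (\ref{wl}). We return to the setting of Subsection 3.3, with $\Sigma=\mathrm{diag}(1,-1)$. Define
\[
\mathcal K_tw=M^{-1}w(M^T)^{-1}-tSw .
\]
This operator preserves symmetric and antisymmetric fields. Take expectations in (\ref{ito}) and replace $\mathcal T$ by $\cL^{-1}$, as in Proposition \ref{expansion}. Up to terms whose source derivatives are $\prec1/n$, we find $\E\Psi_1=\chi\Omega$, where
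\[
\Omega=\tfrac12\log\det(\mathcal K_0^{-1}\mathcal K_1)\big|_{\rm sym}-\tfrac12\log\det(\mathcal K_0^{-1}\mathcal K_1)\big|_{\rm antisym}.
\]

Let $\sigma=\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$, $p\in\{p_0,p_1\}$, and $h_x=\eta\cos(p\cdot x)$. Write $\Theta=(|m|^{-2}-S)^{-1}$ and $\varphi=\Theta h$. Add the source $\epsilon h[\sigma,\m]$ to $Z$. By (\ref{Zxi}),
\[
M=M(\epsilon\varphi\sigma,\epsilon^2\mu)+O(\epsilon^3),
\]
where $\mu$ is diagonal and $\|\mu\|_\infty\le CL^{-2}$. We compute the coefficient $\Omega_2$ of $\epsilon^2$ in $\Omega$.

For diagonal $M$, the two odd components cancel in $\Omega$. On the even components $\mathcal K_t$ has a bounded inverse. So $\mu$ contributes $O(\sum_x|\mu_x|)=O(1)$.

Now let $\mu=0$. Then $\det M$ is constant. Hence so are $\det\mathcal K_0$ and the antisymmetric determinant. On symmetric fields, substitute $w_x=e^{\epsilon\varphi_x\sigma}\tilde w_xe^{\epsilon\varphi_x\sigma}$. The term $Sw$ becomes
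\[
\sum_yS_{xy}\,e^{\epsilon(\varphi_y-\varphi_x)\sigma}\,\tilde w_y\,e^{\epsilon(\varphi_y-\varphi_x)\sigma}.
\]
Its first-order part exchanges the odd component $\sigma$ with the identity matrix, through the kernel $R_{xy}=2S_{xy}(\varphi_y-\varphi_x)$. We have
\[
\|Rf\|_2^2\le CL^{-2}(f,(1-S)f)+CL^{-4}\|f\|_2^2 .
\]
So this part contributes $O(\|R\Theta^{1/2}\|_{HS}^2)=O(1)$ to $\Omega_2$.

The second-order part acts on the odd component through the kernel $2S_{xy}(\varphi_y-\varphi_x)^2$. Its contribution on the even components is $O(1)$. Using (\ref{log}), we conclude that
\[
\Omega_2=-\sum_{x,y}\Theta_{xy}S_{xy}(\varphi_x-\varphi_y)^2+O(1)=-\frac{\log L}{\pi\varsigma}\,(\varphi,(1-S)\varphi)+O(1).
\]

On the other hand, the coefficient of $\epsilon^2$ in $\log\det(H\otimes1-Z)$ is $-4(\im m)^2\Tr(GhG^*h)$. Put $g_0=4n\varsigma(\im m)^2$. We obtain
\[
\Pi_j=n\eta^2L^2\,\hat\Theta(p_j)\Big[1+\frac{\chi\log L}{\pi g_0}\big(1-\hat S(p_j)\big)\hat\Theta(p_j)\Big]+O(1).
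\]
Equation (\ref{thouless}) now gives $\eta_LL^2=\omega_0\big(1-\chi\log L/(\pi g_0)\big)+O(1/n)$. Therefore $g_L=g_0-\chi\pi^{-1}\log L+O(1)$. Since $g_0=n\varsigma(4-E^2)+o(1)$, this is (\ref{wl}). \qed

\appendix
\section{Lattice estimates}

For a profile $S$, let $\Theta_t=(|m|^{-2}-tS)^{-1}$. The Gaussian upper bound for the powers of $S$, summed and periodized, gives
\begin{equation}\label{theta}
0\le(\Theta_t)_{xy}\le C\log L\;e^{-c|x-y|/\ell_t}.
\end{equation}
The row sums of $\Theta_t$ are $(|m|^{-2}-t)^{-1}$. Hence the kernel of $t(1-S)\Theta_t=1-(|m|^{-2}-t)\Theta_t$ has $\ell^1$ norm at most $2$. The numbers $m^{\pm2}$ stay away from the range of $t\hat S$, so $(m^{-2}-tS)^{-1}$ has an exponentially decaying kernel. These facts give the bound on $\mathcal J$ in the norms (\ref{norms}).

Comparing the Fourier sum with an integral gives, for bounded $|x-y|$,
\begin{equation}\label{log}
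(\Theta_1)_{xy}=\frac{\log L}{2\pi\varsigma}+O(1).
\end{equation}
The effective resistance between two points of a square in $\Lambda$ is $O(\log L)$. Equivalently, for every square $\square$,
\begin{equation}\label{osc}
\max_{x,y\in\square}|\phi_x-\phi_y|^2\le C\log L\sum_{x\in\square}\Gamma(\phi)_x .
\end{equation}

Finally, suppose that a periodic symbol satisfies $|\partial^\gamma\hat K(p)|\le C_\gamma(\ell^{-1}+|p|)^{-j-|\gamma|}$, with $0\le j\le2$ and $\ell\le CL$. Dyadic decomposition and summation by parts show that its kernel has $\ell^1$ norm at most $C\ell^j\log L$ and is negligible beyond $L^\eps\ell$. This applies to $\nabla^{2-j}(|m|^{-2}-V_t)^{-1}$. With $j=0$, it also applies to $(m^{-2}-V_t)^{-1}$. This gives the bound on $\mathcal J$ in Subsection 3.6.

\section{Proof of Lemma \ref{apriori}}

Write $G=G_{t\wedge\tau}$ and $T_{xy}=n^{-1}\|G_{xy}\|_{HS}^2$. The two odd entries of $\partial_yu_x$ are $T_{xy}-(\Theta_t)_{xy}$ and $T_{yx}-(\Theta_t)_{xy}$. By (\ref{stop}) and (\ref{theta}), the following hold up to time $\tau$:
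\begin{itemize}
\item $T_{xy}\le C\log L$;
\item the row and column sums of $T$ are at most $C\ell_t^2$;
\item the parts of these sums with $|x-y|>L^\eps\ell_t$ are $o(\ell_t^2)$.
\end{itemize}
Let $u$ now denote the scalar entry belonging to $G$. Before time $\tau$, It\^o's formula gives
\begin{equation}\label{dG}
dG=-G\,dH\,G+GDG\,dt,\qquad D_{xy}=\delta_{xy}(Su)_x+\chi n^{-1}S_{xy}(G_{yx})^T .
\end{equation}
The matrix $D$ has finite range. Since $\|G_{xy}\|\le(nT_{xy})^{1/2}$, we have $\|D\|\le n^{-1/3}$. The Ward identity gives
\[
GG^*=G^*G\le C\ell_t^2\im G,\qquad\|G\|\le C\ell_t^2 .
\]

\emph{Size of the blocks.} For even $p$, let $N_p(Y)=(\E\,n^{-1}\Tr|Y|^p)^{1/p}$. Suppose that $dY=\sum_iA_i\,dB_i+R\,dt$, with independent real Brownian motions $B_i$. It\^o's formula for the Hermitian dilation of $Y$, together with H\"older's inequality, gives
\[
\frac d{dt}N_p(Y)^2\le2N_p(Y)N_p(R)+C_pN_{p/2}\Big(\sum A_iA_i^*\Big)+C_pN_{p/2}\Big(\sum A_i^*A_i\Big).
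\]
For $Y=G_{xy}$, we have
\[
\sum A_iA_i^*\le2\sum_z(ST)_{zy}\,G_{xz}G_{xz}^*\le C\ell_t^2\log L\,\im G_{xx}.
\]
The other sum satisfies the same bound with $G_{yy}$.

Put $y_t=\max_{x,y}N_p(G_{xy})$. The Ward identity and H\"older's inequality give $N_p(R)\le Cn^{-1/3}\ell_t^2y_t$. Hence
\[
y_t^2\le1+C_p\int_0^t\ell_s^2\big(y_s\log L+n^{-1/3}y_s^2\big)ds .
\]
It follows that $\sup_ty_t\le C_p\log^2L$. The $L^p(\mathbb P)$ norm of $\|G_{xy}\|$ is at most $n^{1/p}y_t$. As $p$ is arbitrary, $\|G_{xy}\|\prec1$.

\emph{Decay.} Fix $t$ and a large integer $K$. Put $r=L^\eps\ell_t$ and $w(\rho)=(1+\rho/(Kr))^K$. For $s\le t$ define
\[
Y_s=\max_{A,B\subset\Lambda}w(\mathrm{dist}(A,B))\;\E\|1_AG_{s\wedge\tau}1_B\|_{HS}^2 .
\]
Then $Y_0\le nL^2$. Fix $A$ and $B$ at distance $\rho$. Let $\rho_0$ be the range of $S$. Note that
\[
w(\rho)\le e^2\,w\big((\rho-2r)_+\big),\qquad w(\rho)\le C_K\,w\big((\rho/2-\rho_0)_+\big).
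\]

In $1_AGDG1_B$, either the left index of $D$ is at distance at least $\rho/2$ from $A$, or its right index is at distance at least $\rho/2-\rho_0$ from $B$. Since $\|D\|\,\|G\|=o(\ell_s^2)$, the drift in (\ref{dG}) contributes at most $o(1)\,C_K\ell_s^2Y_s/w(\rho)$ to the derivative of $\E\|1_AG1_B\|_{HS}^2$.

The It\^o correction is at most
\[
2n\,\E\Big\{1_{\{s\le\tau\}}\sum_{z,z'}S_{zz'}\Big(\sum_{x\in A}T_{xz}\Big)\Big(\sum_{y\in B}T_{z'y}\Big)\Big\}.
\]
We split this sum into three parts.
\begin{itemize}
\item If $z$ is within distance $r$ of $A$, the first factor is at most $C\ell_s^2$, and $z'$ is at distance at least $\rho-2r$ from $B$. These terms contribute at most $C\ell_s^2Y_s/w(\rho)$.
\item The terms with $z'$ within distance $r$ of $B$ are bounded in the same way.
\item In the remaining terms both factors are $o(\ell_s^2)$, and one of the two distances is at least $\rho/2-\rho_0$. They contribute at most $o(1)\,C_K\ell_s^2Y_s/w(\rho)$.
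\end{itemize}
For large $n$ we therefore have
\[
Y_s\le nL^2+C_0\int_0^s\ell_{s'}^2Y_{s'}\,ds',
\]
with $C_0$ independent of $K$. Gronwall's inequality gives $Y_t\le L^{C_1}$, with $C_1$ independent of $K$. Thus
\[
\E\|G_{xy}\|^2\le K^KL^{C_1-K\eps}\qquad\text{for }|x-y|\ge L^{2\eps}\ell_t .
\]
Since $K$ is arbitrary and $\|G\|\le CL^2$, these blocks are negligible. \qed

\end{document}
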